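\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbf Z}}
\def\T{{\mathbf T}}
\def\eps{\varepsilon}
\def\ov{\overline}

\title{On Pairwise Independent Joinings of Transformations\\ of Polynomial Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

A.~del Junco and D.~Rudolph \cite{JR} called a transformation {\it pairwise
independently determined} (PID) if the product measure is its only pairwise
independent self-joining of each order. This property carries mixing and minimal
self-joinings from order two to all orders. It fails in the presence of a
non-constant eigenfunction or of positive entropy. They asked whether every weakly
mixing transformation of zero entropy is PID (see also \cite[Q9]{R24}).

B.~Host \cite{H} proved PID for continuous singular spectrum, V.V.~Ryzhikov
\cite{R93} for mixing transformations of finite rank, and Ryzhikov and
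J.-P.~Thouvenot \cite{RT} for weakly mixing quasi-simple flows. \'E.~Janvresse and
T.~de la Rue \cite{JdR} treated joinings of finite-valued processes in which one
coordinate is a continuous function of the other two. More is known about the
pairwise independent joinings that are limits of off-diagonal measures. Ryzhikov
\cite{R11} showed that an ergodic homoclinic group makes them trivial, and the
recent solution of Rokhlin's multiple mixing problem \cite{O} gives the same for
every mixing transformation. These two arguments depend on the joining being such
a limit.

In this note we answer the question of del Junco and Rudolph affirmatively for all
transformations of polynomial complexity. Nothing beyond weak mixing is assumed
about the spectrum, the correlations or the self-joinings of order two. The case of
zero entropy with faster complexity growth remains open.

The proof turns a non-trivial joining into an algebraic object. Its plan (a closure
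operation, a modular lattice, a group configuration) is borrowed from geometric
stability theory \cite{P}, and the passage from a chain condition to commuting
projections has a counterpart in the work of A.~Chevalier and E.~Hrushovski
\cite{CH}. No model theory is needed to read it. Unimodular functions are also
extracted from operator identities in \cite{O}, where the identities come from
arrays of times. The alternative that ends our proof (dissociated or polynomial)
is the one used there.

\section{Polynomial complexity and some applications}

All transformations are automorphisms of Lebesgue probability spaces. For a finite
partition $\xi$ let $d^\xi_N(u,v)$ be the proportion of those $n\in[0,N)$ for which
$T^nu$ and $T^nv$ lie in different atoms of $\xi$.

{\bf Polynomial complexity.} We say that $T$ has {\it polynomial complexity} if
there are $\kappa,\gamma>0$ with the following property. For every finite partition
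$\xi$ and every $\eps>0$ there are arbitrarily large $N$ such that some set of
measure at least $\gamma$ is covered by at most $N^\kappa$ balls of
$d^\xi_N$-radius $\eps$.

Finite lower slow entropy at the polynomial scale \cite{KT} is sufficient for this.
By the Shannon--McMillan--Breiman theorem, an ergodic transformation of polynomial
complexity has zero entropy.

\medskip
{\bf THEOREM 1.} {\it Let $T$ be weakly mixing and of polynomial complexity. Then
every pairwise independent joining of $T$ with two arbitrary transformations is the
product measure.}

\medskip
{\bf COROLLARY.} {\it Let $T_1,\dots,T_n$ be weakly mixing and of polynomial
complexity. Their only pairwise independent joining is the product measure. In
particular, each $T_i$ is PID, and if the $T_i$ are pairwise disjoint, then they
are jointly disjoint. For any $S$, the product $T_1\times S$ has no non-trivial
factor that is independent of each of the two coordinates.}

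\medskip
Proof of Corollary. If a pairwise independent joining is not the product, take a
minimal dependent family of coordinates $x_1,\dots,x_m$. Then $m\geq3$, and $x_1$,
$x_2$, $(x_3,\dots,x_m)$ are pairwise independent but not independent. This
contradicts Theorem 1. A factor as in the last assertion is, by Theorem 1,
independent of the whole product, so it is trivial.

\medskip
For $S=T_1$ the last assertion answers \cite[Q10]{R24} in this class.

{\bf Examples.} It is enough to check the definition, with fixed $\kappa$ and
$\gamma$, on a dense family of partitions. So Theorem 1 applies to the following
systems whenever they are weakly mixing.

(1) Interval exchanges and transformations of finite rank.

(2) Invariant measures of a subshift that has at most $N^\kappa$ words of length
$N$ for infinitely many $N$.

(3) Invariant measures of a diffeomorphism of a compact manifold with
$\|DT^n\|\leq Cn^k$. Here one takes partitions with null boundaries and covers the
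manifold by balls of radius $\delta N^{-k}$. This class contains the time-one maps
of all smooth time changes of nilflows and of unipotent flows on compact
homogeneous spaces.

\section{Negligible factors and commuting projections}

We identify a system with its $\sigma$-algebra, denote every transformation by $T$,
and write $Tf=f\circ T$ and $e(s)=e^{2\pi is}$. For factors, $AB$ means $A\vee B$,
$A\perp B$ means independence, and $A\perp_CB$ means independence relative to $C$.
To {\it glue} systems over a common factor is to form their relatively independent
joining. We use two standard facts; for the use of the first, compare \cite{LPT}.

(G) If copies $U_1,U_2,\dots$ of $U$ are glued over $D$, then the averages of the
copies of $f\in L_2(U)$ converge to $E(f|D)$.

(W) If $y$ is weakly mixing and $y\perp C$, then $y\perp C{\cal I}$, where
${\cal I}$ is the algebra of invariant sets. Indeed, the ergodic averages of $fc$
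tend to $0$ for $c\in L_\infty(C)$ and $f\in L_2(y)$ with zero mean. So on almost
every ergodic component $y$ keeps its law and remains independent of $C$.

\medskip
We need Host's theorem \cite{H} for individual functions, and we include a proof of
this form.

\medskip
{\bf LEMMA 1.} {\it Let $C,y,z$ be pairwise independent, with $y,z$ weakly mixing.
If $f\in L_\infty(C)$ is real and has zero mean, then the spectral measure of
$E(f|yz)$ is absolutely continuous.}

\medskip
Proof. Take $g\in L_\infty(y)$ and $h\in L_\infty(z)$ with zero means. The numbers
$\int T^lf\,T^mg\,T^nh$ are matrix coefficients of the product $\Z^2$-action on any
two of the three factors. Hence they are the Fourier coefficients of a complex
measure on $\{s_1+s_2+s_3=0\}\subset\T^3$, and its projection to any two
coordinates is absolutely continuous with respect to the product of the two
spectral measures. Let $\rho$ be its variation, with projections $\rho_i$ and
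$\rho_{ij}$. Then $\rho_1$ is continuous and
\begin{equation}\label{ac}
\rho_{ij}\ll\rho_i\times\rho_j\qquad(i\neq j).
\end{equation}
It suffices to prove that $\rho_1$ is absolutely continuous. Indeed, the singular
component of $E(f|yz)$ is then orthogonal to all products $gh$, and it lies in
their closed span.

Property (\ref{ac}) passes to restrictions of $\rho$, so suppose that $\rho\neq0$
and $\rho_1$ is singular. By (\ref{ac}), the sets that are measurable mod $\rho$
both in $s_1$ and in $s_2$ form an atomic algebra. Restricting to an atom, we make
this algebra trivial.

Let $e(n_ks_i)\to\theta_i(s_i)$ weakly for $i=1,2,3$. By (\ref{ac}),
$\theta_2\theta_3$ is the complex conjugate of $\theta_1$, and likewise for permuted
indices. So $|\theta_1|=|\theta_2|=|\theta_3|\in\{0,1\}$, and this common modulus
is constant. Therefore the strong closure of the group $\{e(ns_1)\}$ in
$L_2(\rho_1)$ is its weak closure minus $0$, and it is a locally compact group. It
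is not compact, since $\rho_1$ is continuous. By Weil's lemma on cyclic subgroups,
$e(ns_1)$ leaves its compact subsets, that is, tends weakly to $0$. Hence
$\widehat\rho_2(n)\to0$ as $|n|\to\infty$.

Let $\alpha$ be the sum of $\rho_1$ and the singular part of the law of $-s_3$. For
$\rho_2$-almost every $s$, the conditional law of $s_1$ given $s_2=s$ and its
translate by $s$ are both absolutely continuous with respect to $\alpha$. So
$m(s)=\|\alpha\wedge(\alpha*\delta_s)\|>0$. Let $\alpha_r$ be the density of the
convolution of $\alpha$ with the uniform law on $[-r,r]$, and put
$p_r(n)=|\widehat{\sqrt{\alpha_r}}(n)|^2$. Then
$$m(s)\leq\int\sqrt{\alpha_r(u)\alpha_r(u-s)}\,du=\sum_np_r(n)e(ns).$$
Here $\sum_np_r(n)=\|\alpha\|$, and
$\max_np_r(n)\leq(\int\sqrt{\alpha_r})^2\to0$ as $r\to0$ because $\alpha$ is
singular. Integrating against $\rho_2$ we get $\int m\,d\rho_2=0$, a contradiction.

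\medskip
{\bf Negligible factors.} We call $B$ {\it negligible over} $A$, and write
$B\prec A$, if the following holds in every system that contains $AB$. Whenever
$y,z,C$ are jointly independent factors, $y$ and $z$ are weakly mixing and
$C\supset A$, we have
$$y\perp CB\ \hbox{ and }\ z\perp CB\quad\Longrightarrow\quad yz\perp CB.$$
A triple $(y,z,C)$ satisfying all these hypotheses is a {\it test} for $B$ over
$A$. The relation $\prec$ depends only on the joining of $A$ and $B$. It has the
following properties.

(N1) If $B\prec A$, $A\subset A'$ and $B'\subset A'B$, then $B'\prec A'$. Indeed, a
test for $B'$ over $A'$ becomes a test for $B$ once we glue $A'B$ to its system
over $A'B'$.

(N2) If $B_k\prec AB_1\cdots B_{k-1}$ for all $k$, then $\bigvee_kB_k\prec A$. This
is immediate by induction.

(N3) ${\cal I}$ is negligible over the trivial factor, by (W) applied to $yz$.

So a given system has a largest factor $\ov A$ that is negligible over $A$. We call
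it the {\it closure} of $A$ and put $P_A=E(\,\cdot\,|\ov A)$. Closure is monotone
and idempotent. A factor equal to its closure is {\it closed}. A bar will never
denote complex conjugation.

\medskip
{\bf LEMMA 2.} {\it Let $A\subset C\cap D$ and $C\perp_AD$ in a system $U$. Then}
$$P_Cf=P_Af=E(f|\ov A\cap D)\quad\hbox{\it for }f\in L_2(D),\qquad P_CP_D=P_A.$$

Proof. Let $F\subset D$ be generated by the functions $E(g|D)$, $g\in L_2(\ov C)$.
We show that $F\prec A$. Let $(y,z,A')$ be a test for $F$ over $A$ in a system $Z$.
Glue copies $U_1,U_2,\dots$ of $U$ over $D$, and glue the result $U^\infty$ to $Z$
over $AF$. Each of $y,z$ is then independent of $A'U^\infty$. The factor
$C^\infty=\bigvee C_i$ satisfies $C^\infty\perp_AD$, hence $C^\infty\perp_AZ$, and
so $y,z,A'C^\infty$ are jointly independent. The join of the copies of $\ov C$ is
negligible over $C^\infty$, and it contains $F$ by (G). Thus $yz\perp A'F$, as
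required.

Now $F\subset\ov A\cap D$. For $f\in L_2(D)$ and $g\in L_2(\ov C)$ this gives
$\langle f,g\rangle=\langle E(f|\ov A\cap D),g\rangle$. The first assertion
follows, since $\ov A\cap D\subset\ov A\subset\ov C$. It implies
$\ov C\perp_{\ov A}\ov AD$. Applying the first assertion to this relation, we get
$P_D=P_A$ on $L_2(\ov C)$. So $P_DP_C=P_A$, and we take adjoints.

\medskip
Here are three consequences.

(A) {\it $P_Af$ does not change when the ambient system is extended.} Take $C=A$
and let $D$ be the old system.

(B) {\it If $F\prec C$, $A\subset C$ and $F\perp_AC$, then $F\prec A$.} Take
$D=AF$.

(C) {\it If $A$ is closed in $U$ and $V\supset A$, then $V$ is closed in the gluing
$U\times_AV$. If $V$ is ergodic, so is the gluing.} Indeed, $P_V(fg)=gE(f|A)$ for
bounded $f$ on $U$ and $g$ on $V$, and a closed factor contains ${\cal I}$.

\medskip
{\bf Admissible systems.} From now on $X$ is a weakly mixing system of polynomial
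complexity. An ergodic system generated by finitely many copies of $X$ is called
{\it admissible}.

\medskip
{\bf LEMMA 3.} {\it Let $U$ be an admissible factor of an ergodic system $V$, and
let $A_1\supset A_2\supset\dots$ be factors of $V$. Then the restrictions of
$P_{A_k}$ to $L_2(U)$ coincide for all large $k$.}

\medskip
Proof. We may assume that the $A_k$ are closed. First let $U=x$ be one copy of $X$.
Choose finite partitions $\xi_j$ increasing to the partition into points. Choose
$N_j\to\infty$ and partitions $\zeta_j$ of $x$ with at most $N_j^\kappa+1$ atoms as
follows. Every atom but one is {\it good}, that is, lies in a ball of
$d^{\xi_j}_{N_j}$-radius $1/j$, and the good atoms have total measure at least
$\gamma$. Along a subsequence, $H(\zeta_j|A_k)/\log N_j$ converges for every $k$.
The limits are bounded and increase with $k$. So for all large $k<l$ the factors
$B=A_k$ and $A=A_l$ satisfy
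\begin{equation}\label{inf}
H(\zeta_j|A)-H(\zeta_j|B)\leq\frac\gamma2\log N_j\qquad\hbox{for large }j.
\end{equation}
Let $F\subset B$ be generated by the functions $E(f|B)$, $f\in L_2(x)$. It is
enough to prove that $F\prec A$, for then $F\subset A$.

Take a test $(y,z,C)$ for $F$ over $A$, and glue $B$ to its system over $AF$. Now
$y\perp CB$ and $z\perp CB$. By (W), these relations and the joint independence of
$y,z,C$ hold on almost every ergodic component. It suffices to prove $yz\perp CF$
on each such component, so we assume that the system is ergodic. Glue to it
countably many copies of $V$ over $B$. The result is ergodic by (C). Let
$x_1,x_2,\dots$ be the copies of $x$ in it. Each of $y,z$ is independent of
$Cx_1x_2\cdots$, and this factor contains $F$ by (G). We show by induction that
$yz\perp Cx_1\cdots x_m$.

Suppose that $yz$ is independent of $C'=Cx_1\cdots x_{m-1}$ but not of $C'x_m$.
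Regard $\xi_j,\zeta_j$ as partitions of $x_m$. There are real functions $c,g$
bounded by $1$, measurable with respect to $C'$ and to some $\xi_i$ respectively,
such that $E(cg|yz)$ is not constant. By Lemma 1 and a spectral cut-off, there is
$\phi\in L_2(yz)$ with bounded spectral density and $\delta=\int\phi cg>0$.

Put $N=N_j$. On each good atom of $\zeta_j$ let $g_n$ be the value of $T^ng$ at the
centre of the corresponding ball, and let $g_n=0$ elsewhere. Set
$$\Sigma_j=\frac1N\sum_{n<N}T^n\phi\cdot T^nc\cdot g_n.$$
On the good atoms $\Sigma_j$ differs from the ergodic average of $\phi cg$ by at
most $2j^{-1/2}(\frac1N\sum|T^n\phi|^2)^{1/2}$. Hence the event
$G=\{|\Sigma_j|>\delta/2\}$ has probability at least $\gamma-o(1)$ under the joint
law $\nu$ of $yz$ and $(C',\zeta_j)$.

Let $\nu_0$ be the product of these two marginals. Since the spectral density is
bounded, $\|\sum_{n<N}w_nT^n\phi\|^2=O(N)$ uniformly in $|w_n|\leq1$. So
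$\nu_0(G)=O(1/N)$. The relative entropy of $\nu$ with respect to $\nu_0$ is at least
$\nu(G)\log(1/\nu_0(G))-\log2$. As $yz\perp C'$, this means that
$$H(\zeta_j|C')-H(\zeta_j|C'yz)\geq(\gamma-o(1))\log N_j.$$
But $C'\supset A$ and $x_m\perp_BC'yz$, so the left side is at most
$H(\zeta_j|A)-H(\zeta_j|B)$. This contradicts (\ref{inf}).

In general write $U=x_1\cdots x_m$ and $U_i=x_1\cdots x_i$. Apply the case just
proved to $x_i$ and the sequence $A_kU_{i-1}$. For large $k<l$, with $B=A_k$ and
$A=A_l$, we find that $x_i$ is independent of $\ov{BU_{i-1}}$ relative to
$\ov{AU_{i-1}}$. By Lemma 2, $P_{BU_{i-1}}P_{AU_i}=P_{AU_{i-1}}$, and therefore
$P_BP_{AU_i}=P_BP_{AU_{i-1}}$ for every $i$. Thus $P_BP_{AU}=P_BP_A=P_A$, which
proves the lemma.

\medskip
{\bf LEMMA 4.} {\it In an admissible system all projections $P_A$ commute.}

\medskip
Proof. Let $A,B$ be closed in $U$. Form a Markov chain of copies $U_0,U_1,\dots$ of
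$U$, gluing $U_{k+1}$ to $U_k$ over $A$ for even $k$ and over $B$ for odd $k$. Put
$V_k=\bigvee_{i\geq k}U_i$. By (C), $V_0$ is ergodic and $V_{k+1}$ is closed in
$V_k$. So every $V_k$ is closed in $V_0$. For $R=P_AP_BP_A$, $f\in L_2(U_0)$ and
$k\geq1$ we have
$$\|E(f|V_{2k+1})\|=\|R^kf\|.$$
By Lemma 3 this is independent of $k$ for large $k$. So the positive contraction
$R$ is a projection. Then $\|(1-P_A)P_BP_Af\|^2=\langle(R-R^2)f,f\rangle=0$. Thus
$P_B$ preserves $L_2(A)$ and commutes with $P_A$.

\medskip
For closed factors write $A+B=\ov{AB}$. In an admissible system
$P_AP_B=P_{A\cap B}$, and we have the {\it modular law}
\begin{equation}\label{mod}
(A+B)\cap C=A+(B\cap C)\qquad\hbox{if }A\subset C.
\end{equation}
Indeed, $B\perp_{B\cap C}C$ by Lemma 4, so $AB\perp_{A(B\cap C)}C$, and Lemma 2
applies.

\section{Characters of a pairwise independent joining}

Suppose that Theorem 1 fails for $X$.

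\medskip
{\bf LEMMA 5.} {\it There is an admissible system $W$ containing a copy $x$ of $X$,
factors $p\subset Y$ with $Y\perp x$, and closed factors $a,b,c\supset\ov p$ that
are pairwise independent relative to $\ov p$, such that the following holds. There
are unimodular $\chi\in L_\infty(a)$, $\psi\in L_\infty(b)$ with
$\chi\psi\in L_\infty(c)$, and real $f\in L_\infty(x)$, $g\in L_\infty(Y)$ with}
$$P_pf=0,\qquad P_p(f\chi)\,P_p(g\psi)\not\equiv0.$$

Proof. {\bf A triangle.} We first pass to a self-joining of order four (compare
\cite{K}). Take a non-product pairwise independent joining of $X$ with systems $Z$
and $Z'$. Take a bounded real $f$ on $X$ with zero mean and $k=E(f|ZZ')\neq0$. To
independent copies $Z_1,Z_2,Z_1',Z_2'$ glue copies $x_{ij}$ of $X$ over $Z_iZ'_j$.
Any three of the $x_{ij}$ are independent, since each is independent of $Z_i$ and of
$Z_j'$ and three edges of a square form a tree. The integral of the product of the
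four copies of $f$ is the trace of $(kk^*)^2$, where $k$ is regarded as an integral
operator. This trace is positive.

By (W), some ergodic component $U$ of this self-joining is also three-wise
independent and not independent. In $U$ the factors $x=x_{11}$, $y=x_{12}$,
$z=x_{21}x_{22}$ are weakly mixing and pairwise independent, and $x\not\perp yz$.

Let $O$ be the closure of the trivial factor in $U$. By the definition of $\prec$,
the factor $O\cap x$ is independent of $yz$. By (A), $P_O=E(\,\cdot\,|O\cap x)$ on
$L_2(x)$. Hence we can choose bounded real functions $f,g,h$ on $x,y,z$ with
$$P_Of=0,\qquad\int fgh\neq0.$$
By Lemma 2, $\ov x,\ov y,\ov z$ are pairwise independent relative to $O$. Put
$$a_0=\ov x\cap\ov{yz},\qquad b_0=\ov y\cap\ov{xz},\qquad c_0=\ov z\cap\ov{xy}.$$
Two applications of (\ref{mod}) give
$b_0+c_0=(\ov y+c_0)\cap\ov{xz}=\ov{yz}\cap\ov{xy}\cap\ov{xz}$. By symmetry,
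\begin{equation}\label{tri}
a_0+b_0=b_0+c_0=a_0+c_0.
\end{equation}
In $\int fgh$ we may successively replace $f$ by $f_0=P_{yz}f=P_{a_0}f$, then $g$
by $g_0=P_{b_0}g$, then $h$ by $h_0=P_{c_0}h$. So $\int f_0g_0h_0\neq0$.

{\bf A parameter.} Let $W$ be the gluing of $U$ and a copy $U'$ over $\ov x$. By
(C) it is admissible, and closed factors of $U$ and $U'$ remain closed in $W$. Note
that $a_0'=a_0$, and that each of $\ov{y'}$, $\ov{z'}$ is independent of $U$
relative to $O$. Put
$$p=y',\quad Y=yy',\quad B=\ov p,\quad a=a_0+B,\quad b=b_0+B,\quad c=c_0+B.$$
By Lemma 2, the factors $a,b,c$ are pairwise independent relative to $B$, and
$$P_pf=0,\qquad P_af=f_0,\qquad P_bg=g_0.$$
For bounded $u,v$ on $y$ the same lemma gives
$E(uv'|\ov x)=E(u|O\cap y)E(v|O\cap y)$. This function is $y$-measurable, so
$Y\perp x$.

We claim that, for the factor $ab$ (which need not be closed),
\begin{equation}\label{sq}
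E(\,\cdot\,|ab)\ \hbox{ maps }L_2(c)\hbox{ into itself.}
\end{equation}
Let $d=(b_0+b_0')\cap(c_0+c_0')$. By (\ref{mod}) and (\ref{tri}),
$$c_0'+d=(c_0'+b_0'+b_0)\cap(c_0+c_0')=c_0+c_0'.$$
Thus $c_0$ is negligible both over $a_0b_0$ and over $c_0'd$. Both of these lie in
$ab$, because $c_0'\subset a$ and $d\subset b$. Glue countably many further copies
of $W$ to $W$ over $ab$. Every copy of $c_0$ is negligible over $a_0b_0$ and over
$c_0'd$, hence over $U$ and over $c_0c_0'$. Since $c_0c_0'\perp_{c_0}U$, it is
negligible over $c_0$ by Lemma 2. So every copy of $c$ is negligible over $c_0B$,
and (G) gives (\ref{sq}).

{\bf Commuting operators.} For real $v\in L_\infty(b)$ define
$L_v:L_2(a)\to L_2(c)$ by $L_vu=E(vu|c)$. We show that all operators
$L_{v_1}^*L_{v_2}$ commute.

Glue $W$ and a copy $W''$ over $a$; the result is admissible. Identify functions
with multiplication operators and put
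$$G=v_1P_{cb''}v_2,\qquad K=v_3''P_{c''b}v_4''.$$
The two projections commute by Lemma 4. The first commutes with $v_3'',v_4''$, and
the second with $v_1,v_2$. So $GK=KG$.

Since $b''\perp_BW$, Lemma 2 gives $P_{cb''}=E(\,\cdot\,|c)$ on $L_2(W)$. Hence $G$
and $G^*$ map $L_2(a)$ into $L_2(W)$, and the compression of $G$ to $L_2(a)$ is
$L_{v_1}^*L_{v_2}$. In the same way $K$ and $K^*$ map $L_2(a)$ into $L_2(W'')$, and
the compression of $K$ is $L_{v_3}^*L_{v_4}$. As $W\perp_aW''$,
$$\langle Ku_1,G^*u_2\rangle=\langle P_aKu_1,P_aG^*u_2\rangle,\qquad
u_1,u_2\in L_2(a).$$
So the compression of $GK$ is the product of the compressions. The same holds for
$KG$, and the compressions commute.

{\bf Eigenvectors.} Disintegrate the measure over $B$. Checking on countable dense
families, we see that pairwise independence, (\ref{sq}) and the commutation
relations hold in almost every fibre. We work in such a fibre.

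Since $a\perp c$, Bessel's inequality bounds the Hilbert--Schmidt norm of $L_v$ by
$\|v\|_2$. The operators $L_{v_1}^*L_{v_2}$ form a commuting family of compact
operators that is closed under adjoints. So $L_2(a)$ has an orthonormal basis of
joint eigenvectors.

Let $\chi$ be a basis vector with $w=L_{v_0}\chi\neq0$ for some $v_0$. For every
$v$ the function $E(vw|a)$ is a multiple of $\chi$. Hence $E(w|ab)=\chi\psi$ with
$\psi\in L_2(b)$. Here $\psi\neq0$, since $\langle w,v_0\chi\rangle=\|w\|^2$. By
(\ref{sq}), $\chi\psi\in L_2(c)$. So $|\chi||\psi|$ is independent of $a$ and of
$b$. Conditioning on $a$ and on $b$, we see that $|\chi|$ and $|\psi|$ are
constant, and we normalize both to be $1$. Then
$$L_v\chi=\chi\psi\int v\psi^{-1}.$$

On a set of fibres of positive measure we have $L_{g_0}f_0\neq0$. Expand $f_0$ in
the basis. We find in each of these fibres a pair $\chi,\psi$ as above with
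$\int f_0\chi\neq0$ and $\int g_0\psi\neq0$. By von Neumann's selection theorem we
can choose, measurably in the fibre, unimodular $\chi\in L_2(a)$, $\psi\in L_2(b)$
with these two properties and with $\chi\psi\in L_2(c)$. We put $\chi=\psi=1$ in the
other fibres. Since $P_af=f_0$ and $P_bg=g_0$, the lemma follows.

\medskip
The conclusion of Lemma 5 persists in every admissible extension of $W$, with
$a,b,c$ replaced by their closures. We write $P=P_p$; by (A) this is unambiguous.
Let $V\supset p$ be admissible. A {\it character} of $V$ is a finite product of
functions $\iota(T^n\chi^{\pm1})$ and $\iota(T^n\psi^{\pm1})$, where the $\iota$ are
embeddings of $W$ into $V$ that are the identity on $p$.

\medskip
{\bf LEMMA 6.} {\it If $\theta$ is a character, then $|P\theta|\in\{0,1\}$ almost
everywhere. That is, in almost every fibre over $\ov p$ the function $\theta$ is
constant or has zero mean.}

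\medskip
Proof. For each term $\iota(T^n\chi^{\pm1})$ of $\theta$ glue to $V$ a new copy of
$W$ over $\iota a$, and take the function $T^n\psi^{\pm1}$ in this copy. For a term
of the other type exchange the roles of $(a,\chi)$ and $(b,\psi)$. Let $\theta'$ be
the product of the functions taken. The new system is admissible by (C).

Let $B$ be the closure of $p$ in $V$. Let $b^*$ be generated by $B$ and the new
copies of $b$ (of $a$, for terms of the second type), and let $c^*$ be generated by
$B$ and the new copies of $c$. Then
$$b^*\perp_BV,\qquad c^*\perp_BV,\qquad\theta'\in L_\infty(b^*),\qquad
\theta\theta'\in L_\infty(c^*).$$
By Lemma 2, $P_{b^*}(\theta\theta')=\theta'P\theta$. By Lemma 4 this function is
$\ov{c^*}$-measurable, and hence so is $\theta^{-1}P\theta$. The latter belongs to
$L_2(V)$, where $P_{c^*}=P$. Therefore
$\theta^{-1}P\theta=P(\theta^{-1}P\theta)=|P\theta|^2$, and
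$|P\theta|=|P\theta|^2$.

\section{Relations between characters and entropy}

The base $\ov p$ need not be independent of $x$, so the relations between
characters may vary from fibre to fibre. Using $Y\perp x$, we now obtain relations
that do not vary.

\medskip
{\bf LEMMA 7.} {\it There are an ergodic system $V\supset x$, a closed factor $B$,
a real $f\in L_\infty(x)$ with $|f|\leq1$ and $E(f|B)=0$, unimodular functions
$\chi_j$ and sets $S_j\in B$ of equal positive measure $(j\in\Z)$, a number
$\eps>0$ and an ideal $I\subset\Z[t^{\pm1}]$ such that

{\rm (a)} $|E(\chi_jT^jf|B)|\geq\eps$ on $S_j$;

{\rm (b)} for $R=\sum r_jt^j$, almost everywhere on $\bigcap_{r_j\neq0}S_j$ the
function $|E(\prod\chi_j^{r_j}|B)|$ equals $1$ if $R\in I$, and $0$ if
$R\notin I$.}

\medskip
Proof. {\bf A minimal set.} In Lemma 5 assume that $|f|,|g|\leq1$. Choose $\eps>0$
so that
$$E_0=\{|P(f\chi)|\geq\eps,\ |P(g\psi)|\geq\eps\}$$
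has positive measure. Call a set of positive measure in $\ov p$ a {\it base set}.
For a base set $E$ let $[E]$ be the factor generated by $p$ and $1_E\psi$. After
replacing $W$ by an admissible extension, we can find a base set $E\subset E_0$
such that
\begin{equation}\label{min}
[E]\prec[S]\quad\hbox{for every base set }S\subset E\hbox{ in every admissible
extension of }W.
\end{equation}
Indeed, otherwise there are increasing admissible extensions and decreasing base
sets $E_k$ in them with $[E_k]\not\prec[E_{k+1}]$. The union of these systems is
ergodic, and the closures $A_k$ of $[E_k]$ decrease in it. By Lemma 3,
$P_{A_{k+1}}\psi=P_{A_k}\psi$ for large $k$. Multiplying by the
$\ov p$-measurable function $1_{E_k}$, we get
$P_{A_{k+1}}(1_{E_k}\psi)=1_{E_k}\psi$, a contradiction.

{\bf A copy of $\psi$ independent of $x$.} Take $m$ with $m\mu(E)>\eps^{-2}$, and
glue copies $W_1,\dots,W_m$ of $W$ over $Y$. Since $x\perp Y$, we have
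$x_i\perp W_j$ for $i\neq j$. By (W) we can pass to an ergodic component on which
this still holds.

On a base set, more than $\eps^{-2}$ of the copies of $E$ occur simultaneously. In
a fibre over this set, the corresponding copies of $\psi$ all have inner product of
modulus at least $\eps$ with the common function $g$. By Bessel's inequality two of
them are not orthogonal, and by Lemma 6 these two are proportional. We obtain an
admissible system $V_0=WW'$, where $W'$ is a copy of $W$ over $Y$ with $W'\perp x$,
and a base set $S\subset E\cap E'$ over which $\psi/\psi'$ is constant in fibres.

For every finitely supported sequence of integers $k_n$ we have
\begin{equation}\label{rel}
\Big|P\prod_nT^n\chi^{k_n}\Big|=\Big|P\prod_nT^n\psi'^{\,k_n}\Big|\qquad
\hbox{on }\bigcap_{k_n\neq0}T^{-n}S.
\end{equation}
Indeed, on this set we may replace $\psi'$ by $\psi$. In each fibre the two
products and their product are then pairwise independent. If one of the two is
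constant, the other is independent of itself and so is constant too. Lemma 6 gives
(\ref{rel}).

{\bf A second transformation.} Let $\sigma$ be the automorphism of $V_{-1}=xW'$
that equals $T$ on $x$ and the identity on $W'$. It commutes with $T$. Suppose that
$\sigma$ has been extended to an embedding of $V_{n-1}$ into an admissible system
$V_n\supset V_{n-1}$. Take a new copy of $V_n$, identify its factor $V_{n-1}$ with
$\sigma V_{n-1}$, glue, and let $V_{n+1}$ be an ergodic component. Then $\sigma$
extends to an embedding of $V_n$ into $V_{n+1}$.

Take the union of the $V_n$ and its natural extension with respect to $\sigma$. We
get a system $V$ with an automorphism $\sigma$ commuting with $T$. It is the
increasing union of the admissible systems $\sigma^{-n}V_{2n}$, so it is ergodic.
Let $B$ be the closure of $p$ in $V$. As $\sigma$ fixes $p$, it preserves $B$ and
commutes with $P=E(\,\cdot\,|B)$. Put
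$$\chi_j=\sigma^j\chi,\qquad1_{S_j}=\sigma^j1_S.$$
Since $\sigma^jf=T^jf$, assertion (a) holds. Since $\sigma$ fixes $\psi'$ and $E'$,
we have $S_j\subset E'$, and (\ref{rel}) holds with $\chi_j,S_j$ in place of
$\chi,S$.

{\bf Fields of groups.} Consider the countable group generated by all $T^n\psi'$
and $T^n\chi_j$. Let $\Gamma_\omega$ be its quotient by the functions that are
constant in the fibre over the point $\omega$ of $B$. We write $\Gamma_\omega$
additively. By Lemma 6 its non-zero elements have zero mean in the fibre. A
{\it field} is a measurable $T$-equivariant family of subgroups
$K_\omega\subset\Gamma_\omega$. Let $[K]$ be the factor generated by $B$ and the
functions $\theta\,1_{\{\theta\in K_\omega\}}$.

For fields $L\subset K$ let $\widehat{K/L}$ be the extension of $B$ whose fibres
are the compact duals of $K_\omega/L_\omega$ with Haar measure. We call $K/L$
{\it small} if $\widehat{K/L}\prec B$. By (N1) and (N2), smallness is preserved by
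equivariant isomorphisms, by passing to subgroups and by finite direct sums.
Moreover,
\begin{equation}\label{small}
K/L\hbox{ is small}\quad\Longleftrightarrow\quad[K]\prec[L].
\end{equation}
To see this, note that the fibre of $[K]$ is a principal homogeneous space of the
dual of $K_\omega$. It carries the invariant measure, because the non-zero
characters have zero mean. The factor $[L]$ is its quotient by the annihilator of
$L_\omega$. Glue $[K]$ and a copy $[K]'$ over $[L]$. The map
$(u,u')\mapsto(u,u'-u)$ identifies the result with $[K]\times_B\widehat{K/L}$. By
(B), each side of (\ref{small}) is equivalent to $[K]'\prec[K]$.

For a base set $D\subset E'$ let $M^D_\omega$ be generated by those $T^n\psi'$ for
which $T^n\omega\in D$, and put $M=M^{E'}$. We call a field $L\subset M$
{\it dense} if $[M]\prec[L]$. We need three facts.

(D1) $M^D$ is dense for every base set $D\subset E'$ of any of the systems
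$\sigma^{-n}V_{2n}$. This is (\ref{min}) for $W'$.

(D2) If $L$ and $L'$ are dense, so is $L\cap L'$. Indeed, $M/(L\cap L')$ embeds in
$M/L\oplus M/L'$, and (\ref{small}) applies.

(D3) If a measurable equivariant homomorphism $\phi:L\to\Gamma$, $L\subset M$,
vanishes on a dense field, then $\phi=0$. Indeed, its kernel $N$ is dense. So $M/N$
is small, and so is $L/N\cong\phi(L)$. By (\ref{small}), $[\phi(L)]\prec B$. Since
$B$ is closed, $\phi(L)=0$.

{\bf The ideal.} By (\ref{rel}), the assignment $T^n\psi'\mapsto T^n\chi_j$ for
$T^n\omega\in S_j$ defines a measurable equivariant homomorphism
$\phi_j:M^{S_j}\to\Gamma$. For $R=\sum r_jt^j$ the homomorphism
$\phi_R=\sum r_j\phi_j$ is defined on the field $\bigcap_{r_j\neq0}M^{S_j}$, which
is dense by (D1) and (D2). Put
$$I=\{R:\ \phi_R=0\}.$$
By (D2) and (D3), $I$ is an additive group. The automorphism $\sigma$ fixes $\psi'$
and takes $(\chi_j,S_j)$ to $(\chi_{j+1},S_{j+1})$. So $\phi_R=0$ if and only if
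$\phi_{tR}=0$, and $I$ is an ideal.

Over $\bigcap_{r_j\neq0}S_j$ the class of $\prod\chi_j^{r_j}$ is $\phi_R(\psi')$.
If $R\in I$, this class is zero. Conversely, suppose that the subset $D$ on which
it is zero has positive measure. By (A), $D$ belongs to some $\sigma^{-n}V_{2n}$.
By equivariance $\phi_R$ vanishes on $M^D$, so $R\in I$ by (D1) and (D3). Together
with Lemma 6 this proves (b).

\medskip
Proof of Theorem 1. In the setting of Lemma 7 choose $B$-measurable functions $u_j$
with $|u_j|=1_{S_j}$ and $u_jE(\chi_jT^jf|B)\geq0$. By (a), the averages
$Z_N=\frac1N\sum_{0\leq j<N}u_j\chi_jT^jf$ satisfy
\begin{equation}\label{pos}
\int Z_N\geq\eps\mu(S_0)>0\qquad\hbox{for all }N.
\end{equation}

Suppose that for some minimal prime ideal $J$ over $I$ the class of $t$ is not a
root of unity in $\Z[t^{\pm1}]/J$. Then the fraction field has an absolute value
with $|t|\neq1$. This is clear if $t$ is transcendental, and it is Kronecker's
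theorem otherwise. Choose $q\geq1$ with $|t|^q\notin[1/2,2]$. Then

(i) $I$ contains no non-zero polynomial in $t^q$ with coefficients $0,\pm1$.

\noindent
If there is no such $J$, then some $t^q-1$ lies in all of the finitely many minimal
primes over $I$. Then

(ii) $(t^q-1)^d\in I$ for some $q,d\geq1$.

\medskip
{\bf Case (i).} For $w\neq0$ and $|\theta|=1$ convexity gives
$$e^{{\rm Re}(w\theta)}\leq\cosh|w|+{\rm Re}(w\theta)\,\frac{\sinh|w|}{|w|}.$$
Let $w_j$ be real numbers with $|w_j|\leq1$, and let $\lambda>0$. Apply the
inequality with $w=q\lambda w_ju_j$ and $\theta=\chi_j$, and multiply over the $j<N$
in one residue class mod $q$. By (i) and (b), every non-constant monomial in the
product has zero conditional mean. H\"older's inequality over the $q$ classes now
gives
$$\int\exp\Big(\lambda\,{\rm Re}\sum_{j<N}w_ju_j\chi_j\Big)\leq e^{q\lambda^2N/2}.$$
So for $\eta>0$ the probability that ${\rm Re}\sum w_ju_j\chi_j\geq\eta N$ is at
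most $e^{-\eta^2N/2q}$.

The entropy of $X$ is zero. Hence, outside a set of measure $o(1)$, the vector
$(T^jf)_{j<N}$ is uniformly $\eta$-close to one of $e^{o(N)}$ fixed vectors
$(w_j)$. Summing over these vectors, we get $\limsup\int{\rm Re}\,Z_N\leq2\eta$. For
small $\eta$ this contradicts (\ref{pos}).

\medskip
{\bf Case (ii).} Choose measurably a typical point $v_\omega$ in each fibre over
$B$. By (b), for almost every point $v$ of this fibre the assignment
$$t^j\mapsto\chi_j(v)/\chi_j(v_\omega)\qquad(\omega\in S_j)$$
defines a character of a subgroup of the additive group $\Z[t^{\pm1}]/I$. Extend it
to the whole group. By (ii), on each progression $j=qm+i$ its value at $t^j$ is
$e(\pi(m))$, where $\pi$ is a real polynomial of degree less than $d$ that depends
on $v$ and $i$.

Since $PT^if=0$, we get $Z_N\to0$ in $L_1$ from the following estimate. For bounded
real $F$, for $B$-measurable $w_m$ with $|w_m|\leq1$, and for $k\geq0$,
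\begin{equation}\label{ww}
\limsup_{N\to\infty}\int\sup_{\deg\pi\leq k}
\Big|\frac1N\sum_{m<N}w_m\,e(\pi(m))\,T^{qm}F\Big|\ \leq\ C_k\|PF\|_{2^k}.
\end{equation}

It remains to check (\ref{ww}). By (C) the gluing $V\times_BV$ is ergodic, so $V$
is weakly mixing relative to $B$. Therefore
$$\frac1H\sum_{h=1}^H\|P(F\,T^{qh}F)-PF\cdot T^{qh}PF\|_r\to0\qquad(1\leq r<\infty).$$
Applied to $F-PF$, this shows that $\frac1N\sum w_mT^{qm}(F-PF)\to0$ in $L_2$,
which gives the case $k=0$. For $k\geq1$, van der Corput's inequality and the case
$k-1$ bound the square of the left side of (\ref{ww}) by a constant times
$$\limsup_{H\to\infty}\frac1H\sum_{h=1}^H\|P(F\,T^{qh}F)\|_{2^{k-1}}
\leq\|PF\|_{2^k}^2.$$
So (\ref{ww}) holds, and (\ref{pos}) is contradicted again. Theorem 1 is proved.

\medskip
{\bf REMARK.} Apart from giving zero entropy, polynomial complexity is used only in
Lemma 3. Thus a weakly mixing counterexample of zero entropy to the question of del
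Junco and Rudolph, if there is one, must violate the chain condition of that lemma.

\begin{thebibliography}{99}

\bibitem{CH} A. Chevalier, E. Hrushovski, Piecewise interpretable Hilbert spaces,
arXiv:2110.05142.

\bibitem{H} B. Host, Mixing of all orders and pairwise independent joinings of
systems with singular spectrum, Israel J. Math. 76 (1991), 289--298.

\bibitem{JdR} \'E. Janvresse, T. de la Rue, On a class of pairwise-independent
joinings, Ergodic Theory Dynam. Systems 28 (2008), 1545--1557.

\bibitem{JR} A. del Junco, D. Rudolph, On ergodic actions whose self-joinings are
graphs, Ergodic Theory Dynam. Systems 7 (1987), 531--557.

\bibitem{KT} A. Katok, J.-P. Thouvenot, Slow entropy type invariants and smooth
realization of commuting measure-preserving transformations, Ann. Inst.
H. Poincar\'e Probab. Statist. 33 (1997), 323--338.

\bibitem{K} J.L. King, Ergodic properties where order 4 implies infinite order,
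Israel J. Math. 80 (1992), 65--86.

\bibitem{LPT} M. Lema\'nczyk, F. Parreau, J.-P. Thouvenot, Gaussian automorphisms
whose ergodic self-joinings are Gaussian, Fund. Math. 164 (2000), 253--293.

\bibitem{O} OpenAI, Rokhlin's multiple-mixing problem for one transformation,
preprint, September 2026, github.com/openai/math.

\bibitem{P} A. Pillay, Geometric Stability Theory, Oxford University Press, 1996.

\bibitem{R93} V.V. Ryzhikov, Joinings and multiple mixing of finite rank actions,
Funct. Anal. Appl. 27 (1993), 128--140.

\bibitem{R11} V.V. Ryzhikov, On mixing rank one infinite transformations,
arXiv:1106.4655.

\bibitem{R24} V.V. Ryzhikov, Unsolved problems on joinings, multiple mixing,
spectrum, and rank, arXiv:2405.03641.

\bibitem{RT} V.V. Ryzhikov, J.-P. Thouvenot, Disjointness, divisibility, and
quasi-simplicity of measure-preserving actions, Funct. Anal. Appl. 40 (2006),
237--240.

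\end{thebibliography}
\end{document}
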